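\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,tikz-cd,hyperref}

\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\Fl}{\mathscr{F}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Hb}{\overline{\mathcal{H}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\tK}{\widetilde{K}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem*{Untheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
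\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{The integral Chow ring of proper moduli stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the integral Chow ring of any smooth projective Deligne--Mumford stack whose Chow groups do not grow under field extension. The ring depends only on the homotopy type of the stack, and all of its relations are detected in cobordism by finitely many test families. It injects into integral cohomology when the stabilizers have rank at most three, and this bound is sharp. The results apply to $\Mb_3$, to stable hyperelliptic curves of every genus, and to genus zero stable maps to flag varieties. The main tool is a pushforward without denominators along non-representable morphisms.
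\end{abstract}
\maketitle

\section{Introduction}

Let $\X$ be a smooth, connected, separated Deligne--Mumford stack over $\CC$ with projective coarse space. We call such a stack \emph{projective}. From Section \ref{sec:chow} on we assume that $\X$ has the \emph{weak Chow--K\"unneth property}: the map of integral Chow groups $A^*(\X)\to A^*(\X_F)$ is surjective for every finitely generated field $F/\CC$. This is a condition on generators only, and it can be checked one stratum at a time.

The cycle class map lifts to a map from algebraic to complex cobordism:
$$\begin{tikzcd}
\Omega^*(\X)\arrow[r]\arrow[d] & MU^{*}(\X)\arrow[d]\\
A^*(\X)\arrow[r,"\mathrm{cl}"] & H^{*}(\X,\Z).
\end{tikzcd}$$

When $\X$ is a variety with the weak Chow--K\"unneth property, $\mathrm{cl}$ is an isomorphism \cite[Theorem 4.1]{Tot16}. For a stack the same is true with rational coefficients \cite{CL}. Both proofs integrate against a decomposition of the diagonal, and on a stack the integral has denominators. These are the denominators met by Arena and Obinna: their key sequence for a weighted blow-up splits once the weights are inverted, but it is not left exact over $\Z$ \cite[Theorem 6.1, Example 6.2]{AO}. Integral relations have therefore been found one stack at a time, by using higher Chow groups \cite{Lar,Bis}, by enlarging the stack until its strata can be patched \cite{DLPV,Per,BDL}, or by weighted blow-ups \cite{AO}. Our aim is to determine the relations in general.

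The first result says when integral cohomology sees all of them. The \emph{$p$-rank} of $\X$ is the largest $\rho$ such that some stabilizer contains $(\Z/p)^\rho$.

\begin{Untheorem}[\ref{thm:cycle} The cycle class map]
Let $\X$ be a projective stack with the weak Chow--K\"unneth property, and let $p$ be a prime. The map $A^*(\X)\otimes\Z_p\to H^*(\X,\Z_p)$ is
\begin{enumerate}
\item an isomorphism, if the $p$-rank is at most $1$;
\item an isomorphism onto the even cohomology, if it is at most $2$;
\item injective, if it is at most $3$.
\end{enumerate}
\end{Untheorem}

None of the three bounds can be raised (Example \ref{ex:sharp}). In higher rank, cohomology has to be replaced by cobordism. Let $\LL$ be the Lazard ring, and let $MU^*(\X)\mathbin{\widehat\otimes}_\LL\Z$ be the quotient of $MU^*(\X)$ by the closure of $\LL^{<0}MU^*(\X)$.

\begin{Untheorem}[\ref{thm:MU} Comparison with complex cobordism]
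Let $\X$ be a projective stack with the weak Chow--K\"unneth property. Then $\Omega^*(\X)\to MU^*(\X)$ is an isomorphism of topological rings, and
$$A^*(\X)\cong MU^*(\X)\mathbin{\widehat\otimes}_\LL\Z .$$
\end{Untheorem}

The right side is the target of Totaro's refined cycle map \cite{Tot97}, and the formula is modeled on his conjecture for classifying spaces \cite{Tot99}.

In order to find the relations in practice, we need a way to decide whether a cobordism class vanishes. A \emph{test family} is a morphism $Z\times BA\to\X$, where $Z$ is a smooth projective variety and $A=\prod\mu_{a_i}$ is a finite abelian group. In other words, it is a family of objects over $Z$ on which $A$ acts. A class $\alpha\in\Omega^*(\X)$ has a characteristic number
$$\int_Z\alpha\ \in\ \Omega^*(BA)=\LL[[t_1,\dots,t_l]]/([a_1](t_1),\dots,[a_l](t_l)).$$

\begin{Untheorem}[\ref{thm:test}, \ref{thm:ring} Chow ring of a projective stack]
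Let $\X$ be a projective stack with the weak Chow--K\"unneth property. There are finitely many test families $Z_j\times BA_j\to\X$ such that $\alpha\in\Omega^*(\X)$ is zero if and only if $\int_{Z_j}\alpha=0$ for all $j$.

The ring $A^*(\X)$ is finitely generated. If $y_1,\dots,y_s\in\Omega^{>0}(\X)$ lift homogeneous generators, then
$$A^*(\X)\cong\frac{\Z[y_1,\dots,y_s]}{\bigl(\,\overline G\ :\ G\in\LL[[y_1,\dots,y_s]],\ \int_{Z_j}G(y)=0\text{ for all }j\,\bigr)},$$
where $\overline G$ is the reduction of $G$ modulo $\LL^{<0}$.
\end{Untheorem}

Any test families will do, provided they span the algebraic part of the \emph{rational} homology of the stacks of objects with a faithful abelian action. Testing on objects with automorphisms goes back to Mumford \cite{Mum} and is used in \cite{Lar}. In the Chow ring it can miss classes, already on $\Mb_{1,1}$ (Section \ref{sec:example}). The role of abelian groups is suggested by the character theory of \cite{HKR}.

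The hypothesis holds for many stacks whose integral Chow rings have not been computed.

\begin{Untheorem}[\ref{thm:moduli} Moduli stacks]
The theorems above apply to $\Mb_2$, $\Mb_{2,1}$, $\Mb_3$ and $\Mb_{3,1}$, to the stack $\Hb_g$ of stable hyperelliptic curves for every $g\ge2$, and to $\Mb_{0,n}(G/P,\beta)$ for every flag variety $G/P$ and all $n,\beta$. Moreover:
\begin{enumerate}
\item the integral Chow rings of $\Mb_2$ and $\Mb_{2,1}$ are their even integral cohomology rings;
\item those of $\Mb_3$ and $\Mb_{3,1}$ inject into integral cohomology;
\item if $\beta$ has degree $e$ in a projective embedding, the integral cycle class map of $\Mb_{0,n}(G/P,\beta)$ is bijective for $e\le3$, an isomorphism onto the even cohomology for $e\le5$, and injective for $e\le7$.
\end{enumerate}
\end{Untheorem}

For comparison, Pernice computed $A^*(\Mb_3)$ after inverting $6$ \cite{Per}, and Battistella and Di Lorenzo showed that the cycle class map of $\Mb_{1,n}$ is an isomorphism for $n\le6$ \cite{BDL}. We do not evaluate the characteristic numbers here, so we do not list explicit presentations for these stacks.

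Everything rests on an integral that needs no denominators. It exists on every projective stack, once $\Z$ is replaced by a coefficient ring $\Lambda$ of finite height (Definition \ref{def:height}). The basic example is $\Lambda=\FF_p[v^{\pm1}]$, for which $\Omega_\Lambda=\Lambda\otimes_\LL\Omega$ is algebraic Morava $K$-theory.

\begin{Untheorem}[\ref{thm:push} Pushforward]
Every morphism $f:\X\to\Y$ of projective stacks has a pushforward $f_*:\Omega^*_\Lambda(\X)\to\Omega^*_\Lambda(\Y)$. It is functorial, satisfies the projection formula, and is the usual one when $f$ is representable. If $f$ is birational, for instance a weighted blow-up, then $f_*1$ is a unit and $f^*$ is split injective.
\end{Untheorem}

This is an algebraic counterpart of duality in topological Morava $K$-theory, due to Greenlees--Sadofsky and Strickland for finite groups \cite{GS,Str00} and to Cheng for orbifolds \cite{Che}. The idea of recovering integral information by letting the height grow comes from \cite{RWY,AB,AMS}. Our construction instead follows the pattern of \cite{AO}. We compute on a weighted projective stack, where the class of a point is a difference quotient, and we reduce to that case by a splitting principle.

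\begin{Untheorem}[\ref{thm:split} The splitting principle]
For every projective stack $\X$ there are a weighted projective stack $\cP$, proper representable morphisms
$$\X\xleftarrow{\ \pi\ }\Fl\xrightarrow{\ \phi\ }\cP^r,$$
and a class $\xi\in\Omega^*(\Fl)$, such that $\Phi(\alpha)=\phi_*(\xi\cdot\pi^*\alpha)$ takes the class of any point of $\X$ to the class of a point of $\cP^r$.
\end{Untheorem}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Equivariant cobordism}

Throughout, varieties are quasi-projective over $\CC$, and $S$ denotes a smooth variety. We write $\LL=\Z[x_1,x_2,\dots]$ with $\deg x_i=-i$, and $[a](t)$ for the $a$-series of the universal formal group law. All modules are graded, and limits and power series are formed one degree at a time. Topological theories keep their usual degree, which is twice the codimension.

We will use the following known facts.

\begin{proposition}\label{prop:known}\leavevmode
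\begin{enumerate}
\item \cite{LM} The theory $\Omega^*$ has pullbacks, projective pushforwards and Chern classes. It satisfies the projection formula, transverse base change, homotopy invariance and the projective bundle formula. The maps to $A^*$ and $MU^{2*}$ respect these structures, and $\Omega^*(S)\otimes_\LL\Z=A^*(S)$.
\item \cite{LM} For a closed subscheme $Z$ of a variety $Y$, the sequence $\Omega_*(Z)\to\Omega_*(Y)\to\Omega_*(Y\smallsetminus Z)\to0$ is exact. The $\LL$-module $\Omega_*(Z)$ is generated by resolutions of irreducible subvarieties of $Z$.
\item \cite{LM} There are compatible isomorphisms $\Omega^*(S)_\Q\cong A^*(S)_\Q\otimes\LL$ and $MU^*(S)_\Q\cong H^*(S,\Q)\otimes\LL$.
\item \cite{Vis} The $\LL$-module $\Omega^*(S)$ has a presentation with generators in degrees $0,\dots,\dim S$ and relations in positive degrees. In particular it comes by extension of scalars from $\Z[x_i:i<\dim S]$.
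\item \cite{CS} The $\LL$-module $MU^*(S)$ is finitely presented.
\end{enumerate}
\end{proposition}

\begin{remark}\label{rem:unit}
By (2), $\Omega^j(S)=0$ for $j>\dim S$. If $S$ is connected, $\Omega^*(S)$ is the direct sum of $\LL$ and the nilpotent ideal generated by $\Omega^{>0}(S)$. So for any $\LL$-algebra $\Lambda$, a class in $\Lambda\otimes_\LL\Omega^*(S)$ is a unit as soon as its restriction to one point is.
\end{remark}

\subsection{Coefficients of finite height}

\begin{definition}\label{def:height}
A commutative graded $\LL$-algebra $\Lambda$ has \emph{finite height} if, for some prime $p$ and some $h=p^n-1\ge1$, the elements $p,x_1,\dots,x_{h-1}$ are nilpotent in $\Lambda$ and $x_h$ is a unit. We set $\Omega^*_\Lambda(S)=\Lambda\otimes_\LL\Omega^*(S)$.
\end{definition}

The rings
$$\Lambda_{p,h,b}=\LL[x_h^{-1}]/(p^b,x_1^b,\dots,x_{h-1}^b)$$
have finite height, and they are enough to detect any class.

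\begin{lemma}\label{lem:sep}
A finitely presented $\LL$-module $M$ injects into $\prod_{p,h,b}\Lambda_{p,h,b}\otimes_\LL M$.
\end{lemma}

\begin{proof}
Let $y\in M$ be homogeneous and nonzero. The graded pieces of $M$ are finitely generated groups, so $y\notin p^bM$ for some $p$ and all large $b$. As $M$ is bounded above, for large $b$ all the submodules $x_i^bM$ vanish in the degree of $y$. Choose $h=p^n-1$ so that $x_h$ does not occur in a presentation of $M$. Then $y$ is nonzero in $M/(p^b,x_1^b,\dots,x_{h-1}^b)$. This module has the form $M'[x_h]$, so it injects into its localization at $x_h$.
\end{proof}

For given $p$ and $h$ we write $v=x_h$. We regard $\FF_p[v^{\pm1}]$ and $\Z_p[v^{\pm1}]$ as $\LL$-algebras by sending the other $x_i$ to zero. By Proposition \ref{prop:known}(4),
\begin{equation}\label{eq:large}
\Z_p[v^{\pm1}]\otimes_\LL\Omega^*(S)=A^*(S)\otimes\Z_p[v^{\pm1}]\qquad\text{if }h>\dim S .
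\end{equation}

On the topological side, let $k$ be the $p$-completion of the $MU$-module spectrum $MU/(x_i:i\ne h)$, and put $\tK=k[v^{-1}]$ and $K=\tK/p$. Their coefficients are $\Z_p[v]$, $\Z_p[v^{\pm1}]$ and $\FF_p[v^{\pm1}]$, and $\LL$ acts on their cohomology groups through these rings \cite[Chapter V]{EKMM}, \cite{Str99}. The quotient $k/v$ represents cohomology with coefficients in $\Z_p$. We only use these theories as modules over $MU$.

\subsection{Approximation by varieties}

Let $\X$ be a smooth separated Deligne--Mumford stack with quasi-projective coarse space. It is a quotient stack \cite[Theorem 4.4]{Kre}, so it has a vector bundle $W$, of rank $r$ say, on which all stabilizers act faithfully. Let $X_m\to\X$ be the space of surjections $\cO^{m+r}\to W$. This is a smooth variety. It is open in a vector bundle over $\X$, with complement of codimension $m+1$. Thus $A^*(\X)\to A^*(X_m)$ is onto, and is bijective in degrees at most $m$ \cite{EG}. Likewise $H^j(\X)=H^j(X_m)$ for $j\le2m$.

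\begin{definition}
For any of the theories $T$ above, $T^*(\X)=\varprojlim_m T^*(X_m)$, with the inverse limit topology.
\end{definition}

By the standard comparison of approximations \cite{Tot99,Des,HM}, this is also the limit of $T^*(S)$ over all morphisms $S\to\X$, and it can be computed from other approximations of the same kind. There are continuous pullbacks along all morphisms and continuous pushforwards along proper representable ones, with the formulas of Proposition \ref{prop:known}(1). The homotopy colimit of the $X_m$ is the homotopy type of $\X$, so $MU^*(\X)$ is a homotopy invariant. For $k$, $\tK$ and $K$ the groups in the limit are compact, and the limit is the cohomology of this homotopy type.

\begin{remark}\label{rem:kernel}
For $m\ge l$, an open subset of $X_m$ with complement of codimension at least $l+1$ is a vector bundle over $X_l$. By Proposition \ref{prop:known}(2), the map $\Omega^*(X_m)\to\Omega^*(X_l)$ is onto, and its kernel is generated over $\LL$ by classes of degree greater than $l$. In particular $\Omega^*(\X)\to\Omega^*(X_l)$ is onto.
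\end{remark}

\section{Cobordism of weighted projective stacks}

In this section we construct the integral on powers of $\cP=\cP(a,\dots,a)$, the weighted projective stack of dimension $N$ with all weights equal to $a$. We put
$$t=c_1(\cO(1)),\qquad P(t)=[a](t)^{N+1}.$$

\subsection{Weierstrass division}

\begin{lemma}\label{lem:weier}
Let $\Lambda$ have finite height.
\begin{enumerate}
\item For every $\Lambda$-module $M$, multiplication by $P(t)$ is injective on $M[[t]]$.
\item The ring $\Lambda[[t]]/(P(t))$ is free of finite rank over $\Lambda$, and $t$ is nilpotent in it. It has a $\Lambda$-linear form $\res$, of degree $-N$, with $\res(P(t)/t)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak n$ be the nilpotent ideal $(p,x_1,\dots,x_{h-1})$. For degree reasons the coefficients of $t,\dots,t^h$ in $[p](t)$ lie in $\mathfrak n$. By Lazard's theorem the coefficient of $t^{h+1}$ is $\pm(p^h-1)x_h$ modulo decomposables, so it is a unit. If $p\nmid a'$, then $[a'](t)$ is $t$ times a unit. Composing these series gives $P(t)\equiv t^wu(t)$ modulo $\mathfrak n$, with $w\ge1$ and $u(t)$ a unit.

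Statement (1) follows by filtering $M$ by the powers of $\mathfrak n$. By Weierstrass division, $1,\dots,t^{w-1}$ is a basis of $\Lambda[[t]]/(P(t))$. In this ring $t^w$ vanishes modulo $\mathfrak n$, so $t$ is nilpotent. The coefficient of the basis element $t^{w-1}$ in $P(t)/t$ is congruent to $u(0)$, so it is a unit. We let $\res$ be the coefficient of $t^{w-1}$ divided by this unit.
\end{proof}

\subsection{The cobordism of $\cP^r\times S$}

For $W=\cO(1)$, the approximation $Y_m$ of $\cP$ is the complement of the zero section in the bundle $\cO(a)^{N+1}$ on $\PP^m$. An inverse system is \emph{pro-zero} if, in each degree, every term receives the zero map from some later term. A \emph{pro-isomorphism} is a map with pro-zero kernel and cokernel.

\begin{proposition}\label{prop:P}
Let $T$ be $\Omega$, $\Omega_\Lambda$, $MU$ or $K$. The maps
$$\frac{T^*(S)[t_1,\dots,t_r]}{(t_i^{m+1},\,P(t_i)\ :\ 1\le i\le r)}\longrightarrow T^*(Y_m^r\times S)$$
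form a pro-isomorphism. For $\Omega$ and $\Omega_\Lambda$ they are isomorphisms.
\end{proposition}

\begin{proof}
For an $\LL$-module $M$, let $C_m(M)$ and $D_m(M)$ be the cokernel and the kernel of $P(t)$ on $M[t]/(t^{m+1})$. The localization sequence gives $\Omega^*(Y_m\times S)=C_m(\Omega^*(S))$, as in \cite[Lemma 2.5]{AO}. Iterating proves the algebraic cases.

In the topological cases put $M=T^*(S)$. Up to a shift of degree on the right, the Gysin sequence reads
$$0\to C_m(M)\to T^*(Y_m\times S)\to D_m(M)\to0 .$$
We claim that $D_m(M)$ is pro-zero. Its limit is the kernel of $P(t)$ on $M[[t]]$. This is zero by Lemma \ref{lem:weier}(1), combined for $MU$ with Lemma \ref{lem:sep}. Since $P(t)$ begins with $a^{N+1}t^{N+1}$, the image of $D_{m+N+1}(M)$ in $D_m(M)$ is torsion, hence finite in each degree. So the images of later terms stabilize. The stable images form a surjective system with limit zero, and therefore vanish. This proves the claim and the case $r=1$.

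For general $r$, let the indices $m_1,\dots,m_r$ vary independently. By the claim,
$$C_{m_1}\bigl(T^*(Y_{m_2}\times\dots\times Y_{m_r}\times S)\bigr)\to T^*(Y_{m_1}\times\dots\times Y_{m_r}\times S)$$
is a pro-isomorphism. Each degree of $C_{m_1}(M)$ is the cokernel of a map between finite sums of graded pieces of $M$, so $C_{m_1}$ preserves pro-isomorphisms. We conclude by induction on $r$.
\end{proof}

The claim for $M=\LL$ also shows that $\Omega^*(\cP)=\LL[[t]]/(P(t))$. For the ring $\Omega^*(BA)$ of the introduction, see \cite{Lan,Des}.

By the class of a point of a stack we mean $z_*1$, where $z$ is a morphism from $\Spec\CC$. On $\cP$ it is given by the difference quotient of \cite[Theorem 5.5]{AO}.

\begin{lemma}\label{lem:point}
The class of any point of $\cP$ is $P(t)/t$.
\end{lemma}

\begin{proof}
The projection formula gives $t\cdot z_*1=0$. Hence $z_*1=g(t)P(t)/t=g(0)P(t)/t$ for some series $g$, and $g(0)\in\LL^0=\Z$. In the rational Chow ring, $z_*1$ has degree $1$ and $t^N$ has degree $a^{-N-1}$. Thus $g(0)=1$.
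\end{proof}

\section{The splitting principle}

We now relate an arbitrary projective stack to a power of $\cP$. Let $\chi$ be the standard character of $\mu_a$. The line bundle $\cO(1)\otimes\chi$ and the $a$-th powers of the coordinates define a finite morphism $\PP^N\times B\mu_a\to\cP$. It is the base change of the $a$-th power map $\PP^N\to\PP^N$ along the gerbe $\cP\to\PP^N$. Let
$$\psi:(\PP^N)^r\times B\mu_a^r\to\cP^r$$
be the product of $r$ copies of it.

\begin{theorem}[The splitting principle]\label{thm:split}
For every projective stack $\X$ there are a weighted projective stack $\cP$, proper representable morphisms of projective stacks
$$\X\xleftarrow{\ \pi\ }\Fl\xrightarrow{\ \phi\ }\cP^r,$$
and a class $\xi\in\Omega^*(\Fl)$, such that $\Phi(\alpha)=\phi_*(\xi\cdot\pi^*\alpha)$ takes the class of any point of $\X$ to the class of a point of $\cP^r$.

We can also arrange that $\phi$ and $\psi$ are transverse, with fiber product $[V/\mu_a^r]$ for a smooth projective scheme $V$.
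\end{theorem}

\begin{proof}
Let $\pi:\Fl\to\X$ be the bundle of complete flags $W_1\subset\dots\subset W_r=W$, and put $L_i=W_i/W_{i-1}$. A power of a relatively ample line bundle descends to the coarse space of $\Fl$, which is therefore projective. A stabilizer of $\Fl$ is a finite group of triangular matrices. It contains no nontrivial unipotent element, so it acts faithfully on $\bigoplus L_i$.

Let $a$ be a multiple of the orders of all stabilizers, so that $L_i^a$ descends to the coarse space. Twisting by a sufficiently ample line bundle from the coarse space, we obtain $L_i'$ such that $(L_i')^a$ is generated by $N+1$ sections, for some $N$. These data define $\phi:\Fl\to\cP^r$. It is proper, and it is representable because it is injective on stabilizers.

Set $\xi=\prod_i c_1(L_i^\vee)^{r-i}$. Let $x$ be a point of $\X$, and let $j$ be the map to $\Fl$ from the flag variety over $x$. Then $\pi^*x_*1=j_*1$, and $j^*\xi$ is the class of a point. Hence $\Phi(x_*1)=\phi_*j_*j^*\xi$ is the class of a point.

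The last statement is the covering trick of Bloch and Gieseker. The group $\mathrm{GL}_{N+1}^r$ acts transitively on $(\PP^N)^r$. By Kleiman's theorem, applied to an \'etale atlas of $\Fl$, a general change of the generating sections makes $\phi$ transverse to $\psi$. The fiber product is $[V/\mu_a^r]$ with $V=\Fl\times_{\cP^r}(\PP^N)^r$. Since $\phi$ is representable, $V$ is a smooth algebraic space. It is finite over the coarse space of $\Fl$, so it is projective.
\end{proof}

\section{The pushforward induced by a proper morphism}

This section proves Theorem \ref{thm:push}. We first combine the last two sections into a trace that sends the class of a point to $1$. We then correct the trace by a unit.

\subsection{Notation}

Fix a projective stack $\X$ of dimension $d$, data as in Theorem \ref{thm:split}, a ring $\Lambda$ of finite height, and a form $\res$ as in Lemma \ref{lem:weier}. Let $(T,T_\Lambda)$ be one of the pairs
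$$(\Omega_\Lambda,\Omega_\Lambda),\qquad(MU,\ \Lambda\otimes_\LL MU),\qquad(K,K),$$
where in the last case $\Lambda=\FF_p[v^{\pm1}]$. The tensor product is taken on cohomology groups.

Since $t$ is nilpotent in $\Lambda[[t]]/(P(t))$, Proposition \ref{prop:P} allows us to apply $\res$ in each variable $t_i$ to a class on $\cP^r\times S$. The \emph{trace} is the composition
$$\tau_S:\ T^*(\X\times S)\xrightarrow{\ \Phi\ }T^*(\cP^r\times S)\xrightarrow{\ \res\ }T_\Lambda^*(S).$$
When $S$ is a point we write $\tau$. It then takes values in $\Lambda$.

By construction, $\tau_S$ commutes with pullback in $S$, with multiplication by classes from $S$, and with the maps between our theories. For $\Omega_\Lambda$ it also commutes with projective pushforward in $S$. It is continuous: in each degree it kills the classes vanishing on $X_m\times S$, for some $m$. For $\Omega_\Lambda$ one $m$ works in all degrees, because $x_h$ is a unit.

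For a morphism $s:S\to\X$, let $\gamma_s:S\to\X\times S$ be its graph. This is finite and representable, being a base change of the diagonal.

\begin{lemma}\label{lem:graph}
The class $e_s=\tau_S(\gamma_{s*}1)\in\Omega^0_\Lambda(S)$ is a unit. For every $\alpha\in T^*(\X)$ we have
$$\tau_S(\alpha\cdot\gamma_{s*}1)=e_s\cdot s^*\alpha\quad\text{in }T^*_\Lambda(S).$$
\end{lemma}

\begin{proof}
The restriction of $e_s$ to any point is the trace of the class of a point of $\X$. It equals $1$ by Theorem \ref{thm:split} and Lemmas \ref{lem:point} and \ref{lem:weier}. So $e_s$ is a unit by Remark \ref{rem:unit}. By the projection formula, $\alpha\cdot\gamma_{s*}1=\gamma_{s*}s^*\alpha$ is also the product of $\gamma_{s*}1$ with the class $s^*\alpha$ pulled back from $S$. This gives the formula.
\end{proof}

\subsection{A formula for the pushforward}

Take $T=\Omega_\Lambda$. Passing to the limit, we may replace $S$ by any smooth separated Deligne--Mumford stack $\sS$ with quasi-projective coarse space. The classes $e_s$ define a unit $e\in\Omega^0_\Lambda(\X)$. Set
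$$\int_\X:\Omega^*_\Lambda(\X\times\sS)\to\Omega_\Lambda^{*-d}(\sS),\qquad\int_\X\alpha=\tau_\sS(e^{-1}\alpha).$$
Lemma \ref{lem:graph} gives
\begin{equation}\label{eq:counit}
\int_\X\gamma_{s*}\beta=\beta\qquad\text{for all }s:\sS\to\X\text{ and }\beta\in\Omega^*_\Lambda(\sS).
\end{equation}

\begin{theorem}[Pushforward]\label{thm:push}
For a morphism $f:\X\to\Y$ of projective stacks, put
$$f_*\alpha=\int_\X(1,f)_*\alpha\ \in\ \Omega^*_\Lambda(\Y).$$
This does not depend on any choice. It is functorial, satisfies the projection formula, and is the usual pushforward when $f$ is representable. If $f$ is birational, then $f_*1$ is a unit and $f^*$ is split injective.
\end{theorem}

\begin{proof}
The operation $\int_\X$ commutes with pullbacks, products and proper representable pushforwards in the variable $\sS$. This gives the projection formula. If $f$ is representable, write $(1,f)=(1\times f)\circ\Delta$. Then \eqref{eq:counit} shows that $f_*$ is the usual pushforward.

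Any two integrals commute. Indeed, $\int_\Y$ is composed of operations of the three kinds above and of $\res$. The last commutes with $\int_\X$ by linearity, because every class on $\cP^r\times\X\times\sS$ is a polynomial in the $t_i$ with coefficients from $\X\times\sS$. So if $\int'_\X$ comes from other choices, \eqref{eq:counit} gives
$$\int_\X\alpha=\int_\X\int'_\X\Delta_*\alpha=\int'_\X\int_\X\Delta_*\alpha=\int'_\X\alpha .$$
In the same way, for a second morphism $g$ with source $\Y$,
$$g_*f_*\alpha=\int_\Y\int_\X(1,f,gf)_*\alpha=\int_\X\int_\Y(1,f,gf)_*\alpha=\int_\X(1,gf)_*\alpha .$$

Finally, suppose that $f$ is an isomorphism over a neighborhood of $y=f(x)$. Transverse base change gives $y^*f_*1=\int_\X x_*1=1$, so $f_*1$ is a unit by Remark \ref{rem:unit}. Then $(f_*1)^{-1}f_*$ is a left inverse of $f^*$.
\end{proof}

\section{The Chow ring of a projective stack}\label{sec:chow}

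In this section and the next, $\X$ is a projective stack of dimension $d$ with the weak Chow--K\"unneth property. We use the trace to carry out the Bloch--Srinivas argument with the diagonal, as in \cite[Section 4]{Tot16}.

\subsection{Decomposition of the diagonal}

\begin{proposition}[Key formula]\label{prop:key}
Let $s:S\to\X$ be a morphism and let $\alpha\in T^*(\X)$ be homogeneous. There are finitely many classes $\beta_i\in\Omega^*(\X)$ and $\eta_i\in\Omega^*_\Lambda(S)$ such that
$$s^*\alpha=\sum_i\tau(\alpha\beta_i)\,\eta_i\quad\text{in }T^*_\Lambda(S).$$
For $T=\Omega_\Lambda$ they can be chosen independently of $\alpha$.
\end{proposition}

\begin{proof}
The variety $X_m$ inherits the weak Chow--K\"unneth property. It follows that $A_*(X_m)\otimes A_*(S)\to A_*(X_m\times S)$ is onto. Indeed, a subvariety dominating $S'\subset S$ is equivalent to a constant cycle over the generic point of $S'$, and we can use induction on $\dim S'$. By Proposition \ref{prop:known}(1) and the graded Nakayama lemma, the exterior product is onto for $\Omega^*$ as well.

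With Remark \ref{rem:kernel}, we find $\beta_i\in\Omega^*(\X)$ and $\eta'_i\in\Omega^*(S)$ such that $\gamma_{s*}1-\sum\beta_i\times\eta_i'$ vanishes on $X_m\times S$. If $m$ was chosen large enough, $\tau_S$ kills the product of this difference with $\alpha$. Now Lemma \ref{lem:graph} gives the formula, with $\eta_i=e_s^{-1}\eta_i'$.
\end{proof}

\begin{lemma}\label{lem:finite}\leavevmode
\begin{enumerate}
\item The group $A^*(X_m)$ is finitely generated, and the $\LL$-module $\Omega^*(X_m)$ is finitely presented.
\item The ring $A^*(\X)$ is finite over $\Z[c_1,\dots,c_r]$, where $c_i=c_i(W)$.
\item The map $A^*(\X)_\Q\to H^*(\X,\Q)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $S=X_m$. By \cite[Theorem 3.12]{AO},
$$A^*(\cP^r\times S)=A^*(S)[t_1,\dots,t_r]/(a^{N+1}t_i^{N+1}:1\le i\le r),$$
so the coefficient of $(t_1\cdots t_r)^N$ is well defined. Using it in place of $\res$ gives a trace $\tau^0$ on Chow groups, which sends the class of a point to $D=a^{r(N+1)}$. The proof of Proposition \ref{prop:key} then gives fixed Chow classes $\beta_i,\eta_i$ with
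$$D\cdot s^*\alpha=\sum_i\tau^0(\alpha\beta_i)\,\eta_i\qquad\text{for all }\alpha\in A^*(\X).$$
The integers $\tau^0(\alpha\beta_i)$ can be computed in rational cohomology, which proves (3). The formula also shows that $D\cdot A^*(S)$ is finitely generated.

Next take $\Lambda=\FF_p[v^{\pm1}]$ with $h>\dim S$. By Proposition \ref{prop:key}, $\Omega^*_\Lambda(S)$ is finitely generated over $\Lambda$. By \eqref{eq:large}, $A^*(S)/p$ is finite. This holds for every $p$, so $A^*(S)/D$ is finite and $A^*(S)$ is finitely generated. By Nakayama's lemma, the module over the noetherian ring in Proposition \ref{prop:known}(4) is finitely generated. This proves (1).

The variety $X_0$ is the frame bundle of $W$, so $A^*(X_0)=A^*(\X)/(c_1,\dots,c_r)$. Thus (2) follows from (1).
\end{proof}

\begin{lemma}\label{lem:nondeg}
Let $\alpha\in\Omega^*(\X)$. Suppose that for every ring $\Lambda_{p,h,b}$, and some choice of $\res$ over it, we have $\tau(\alpha\beta)=0$ for all $\beta\in\Omega^*(\X)$. Then $\alpha=0$. Moreover $\Omega^*(\X)$ is torsion-free.
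\end{lemma}

\begin{proof}
By Proposition \ref{prop:key}, $\alpha$ vanishes in every $\Lambda_{p,h,b}\otimes_\LL\Omega^*(X_m)$. So $\alpha=0$ by Lemmas \ref{lem:sep} and \ref{lem:finite}.

Suppose that $q\alpha=0$ for an integer $q\ge1$. Given $p,h,b$, let $b'=b+\operatorname{ord}_p(q)$, and choose $\res$ over $\Lambda_{p,h,b'}$. This ring is a free $\Z/p^{b'}$-module and $\tau(\alpha\beta)$ is killed by $q$, so $\tau(\alpha\beta)$ is divisible by $p^b$. It therefore vanishes in $\Lambda_{p,h,b}$, and the first statement applies.
\end{proof}

The following lemma passes from cobordism back to the Chow ring.

\begin{lemma}\label{lem:series}
Let $y_1,\dots,y_s\in\Omega^{>0}(\X)$ lift homogeneous generators of the ring $A^*(\X)$. Every class in $\Omega^*(\X)$ is a power series in the $y_i$ over $\LL$. A class maps to zero in $A^*(\X)$ if and only if the series can be chosen with coefficients in $\LL^{<0}$. In particular, the kernel of $\Omega^*(\X)\to A^*(\X)$ is the closure of $\LL^{<0}\Omega^*(\X)$.
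\end{lemma}

\begin{proof}
Let $F^j$ consist of the classes whose restriction to every $X_m$ lies in $\LL\cdot\Omega^{\ge j}(X_m)$. Then $F^0=\Omega^*(\X)$, and $F^j$ tends to zero. By Remark \ref{rem:kernel}, $F^{j+1}$ contains every class that vanishes on $X_j$. Applying Proposition \ref{prop:known}(1) to $X_j$, we obtain two facts. A class of degree $j$ that vanishes in $A^j(\X)$ lies in $F^{j+1}$. Also, $F^j/F^{j+1}$ is spanned over $\LL$ by the monomials of degree $j$ in the $y_i$.

By successive approximation, every element of $F^j$ is a series in monomials of degree at least $j$. For a class of degree $j$ in $F^{j+1}$, the coefficients of this series have negative degree.
\end{proof}

\subsection{Comparison with topology}

\begin{theorem}[Comparison with complex cobordism]\label{thm:MU}
The map $\Omega^*(\X)\to MU^*(\X)$ is an isomorphism of topological rings, and $A^*(\X)\cong MU^*(\X)\mathbin{\widehat\otimes}_\LL\Z$.
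\end{theorem}

\begin{proof}
The traces $\tau(\alpha\beta)$ can be computed in $MU$, so the map is injective by Lemma \ref{lem:nondeg}.

Let $N_m$ and $I_m$ be the kernel and the image of $\Omega^*(X_m)\to MU^*(X_m)$. The module $MU^*(X_m)/I_m$ is finitely presented. By Proposition \ref{prop:key}, the image in it of any $\alpha\in MU^*(\X)$ vanishes after tensoring with any $\Lambda$ of finite height. It is therefore zero by Lemma \ref{lem:sep}. Hence $MU^*(\X)=\varprojlim I_m$.

The rational Chow groups of $\X$ vanish above degree $d$. So Lemma \ref{lem:finite}(3) shows that the rational cycle map of $X_m$ is injective for $m\ge d$. By Proposition \ref{prop:known}(3), $N_m$ is then torsion, hence finite in each degree. Since $\varprojlim N_m=0$, the system $N_m$ is pro-zero. Thus $\Omega^*(X_m)\to I_m$ is a pro-isomorphism, which proves the first claim. The second follows from Lemma \ref{lem:series}.
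\end{proof}

In Section \ref{sec:cycle} we will need the analogous statement for $\tK$. Put $R_m=\Z_p[v^{\pm1}]\otimes_\LL\Omega^*(X_m)$ and $R=\varprojlim R_m$.

\begin{proposition}\label{prop:morava}
The map $R\to\tK^*(\X)$ is an isomorphism, and $R$ is free of finite rank over $\Z_p[v^{\pm1}]$. In particular $\tK^*(\X)$ is concentrated in even degrees.
\end{proposition}

\begin{proof}
First take $\Lambda=\FF_p[v^{\pm1}]$. By Proposition \ref{prop:key}, a class $\alpha\in\Omega^*_\Lambda(\X)$ is determined by the traces $\tau(\alpha\beta)$. These depend only on the restriction of $\alpha$ to one $X_m$, so $\Omega^*_\Lambda(\X)$ is finite over $\Lambda$. They can also be computed in $K$, so $\Omega^*_\Lambda(\X)\to K^*(\X)$ is injective. The image is dense by Proposition \ref{prop:key} for $K$, and it is finite in each degree. Hence this map is bijective.

In each degree $R$ and $\tK^*(\X)$ are pro-$p$ groups. As $K^*(\X)$ is even, the long exact sequence for multiplication by $p$ shows that $\tK^*(\X)$ is even and torsion-free, with reduction $K^*(\X)$. By compactness $R/p=\Omega^*_\Lambda(\X)$. So our map is bijective modulo $p$ and has torsion-free target. Nakayama's lemma finishes the proof.
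\end{proof}

\subsection{Test families}

For a finite abelian group $A$, let $\mathscr I_A$ be the stack of objects of $\X$ with a faithful action of $A$. It is finite over $\X$, and it is empty for all but finitely many $A$. A morphism $Z\to\mathscr I_A$ from a smooth projective variety gives a test family. Let $H_A\subset H_*(\mathscr I_A,\Q)$ be the span of the fundamental classes of all such $Z$.

\begin{theorem}[Test families]\label{thm:test}
For each $A$, choose finitely many $Z_j\to\mathscr I_A$ whose classes span $H_A$. A class $\alpha\in\Omega^*(\X)$ is zero if and only if $\int_{Z_j}\alpha=0$ for all of these families.
\end{theorem}

\begin{proof}
Suppose that these integrals vanish. The stacks $BA$ and $\cP^r$ have the weak Chow--K\"unneth property, so Lemma \ref{lem:nondeg} and Theorem \ref{thm:MU} apply to them.

\emph{Step 1: $\int_Z\alpha=0$ for every test family.} We may take $Z$ connected. The kernel of the action is then constant, and after dividing by it we have a morphism $Z\to\mathscr I_A$. Consider its bordism class in $MU_*(\mathscr I_A)_\Q=H_*(\mathscr I_A,\Q)\otimes\LL$. The components of this class are pushforwards of polynomials in the Chern classes of $Z$, so they lie in $H_A$. The component over $\LL^0$ is the fundamental class. By Nakayama's lemma the $Z_j$ generate $H_A\otimes\LL$.

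Hence $q[Z]=\sum\lambda_j[Z_j]$ in $MU_*(\mathscr I_A)$, for some $q\ge1$ and $\lambda_j\in\LL$. The integral is the slant product with the pullback of $\alpha$ to $\mathscr I_A\times BA$. So $q\int_Z\alpha=0$ in the torsion-free ring $MU^*(BA)=\Omega^*(BA)$.

\emph{Step 2: let $V$ be a smooth projective $A$-scheme with a morphism $[V/A]\to\X$, and let $\beta\in\Omega^*([V/A])$. Then $z=\int_V\alpha\beta\in\Omega^*(BA)$ is zero.} By induction on $|A|$, we may assume that $z$ restricts to zero on every proper subgroup.

Every point of $V$ has an invariant affine neighborhood, whose functions are sums of eigenfunctions. So we can cover $V\smallsetminus V^A$ by finitely many invariant open sets $U_i$, each carrying an invertible eigenfunction with a nontrivial character $\chi_i$. The line bundle of $\chi_i$ is trivial on $[U_i/A]$. Put $\epsilon_i=c_1(\chi_i)$.

Let $B_m$ be the approximation of $BA$ by a product of varieties $Y_m$ with $N=0$, and work over $B_m$. Applying the localization sequence once for each $U_i$, we find that $\beta\prod\epsilon_i$ is pushed forward from $V^A\times B_m$. As in Proposition \ref{prop:P}, $\Omega^*(V^A\times B_m)$ is generated over $\Omega^*(B_m)$ by classes of smooth projective varieties $Z\to V^A$. Each of these is a test family. By Step 1 we obtain $z\prod\epsilon_i=0$.

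Let $q_i$ be the order of $\chi_i$. The map $\iota:B(\ker\chi_i)\to BA$ is a base change of $\Spec\CC\to B\mu_{q_i}$. By Lemma \ref{lem:point}, $\iota_*1=q_i+\epsilon_ig_i$ for some $g_i$. Since $z\cdot\iota_*1=\iota_*\iota^*z=0$, we get $q_iz=-\epsilon_ig_iz$. It follows that $z\prod q_i=\pm z\prod\epsilon_ig_i=0$, and so $z=0$.

\emph{Step 3: $\alpha=0$.} Let $\beta\in\Omega^*(\X)$, and apply Step 2 to the scheme $V$ of Theorem \ref{thm:split}. By base change, $\psi^*\Phi(\alpha\beta)$ has integral zero against every class on $(\PP^N)^r\times B\mu_a^r$. On powers of the hyperplane class, the pairing on $\PP^N$ has a triangular matrix with ones on the antidiagonal. Hence $\psi^*\Phi(\alpha\beta)=0$.

The class $\psi_*1$ is pulled back from the coarse space $(\PP^N)^r$, so it is the sum of $a^{rN}$ and a nilpotent class. Since it kills $\Phi(\alpha\beta)$, the latter is torsion, and therefore zero. Thus all traces $\tau(\alpha\beta)$ vanish, and Lemma \ref{lem:nondeg} applies.
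\end{proof}

\begin{theorem}[Chow ring of a projective stack]\label{thm:ring}
The ring $A^*(\X)$ is finitely generated. Let $y_1,\dots,y_s\in\Omega^{>0}(\X)$ lift homogeneous generators, and let the $Z_j$ be as in Theorem \ref{thm:test}. Then
$$A^*(\X)\cong\frac{\Z[y_1,\dots,y_s]}{\bigl(\,\overline G\ :\ G\in\LL[[y_1,\dots,y_s]],\ \int_{Z_j}G(y)=0\text{ for all }j\,\bigr)} .$$
\end{theorem}

\begin{proof}
Finite generation is Lemma \ref{lem:finite}(2). If the integrals of $G(y)$ vanish, then $G(y)=0$ by Theorem \ref{thm:test}, so $\overline G$ is a relation. Conversely, let $g\in\Z[y_1,\dots,y_s]$ be a homogeneous relation. By Lemma \ref{lem:series}, $g(y)=G'(y)$ for a series $G'$ with coefficients in $\LL^{<0}$. Then $G=g-G'$ has $G(y)=0$ and $\overline G=g$.
\end{proof}

\subsection{An example: test families on $\Mb_{1,1}$}\label{sec:example}

Cobordism cannot be avoided in Theorem \ref{thm:test}. We have $\Mb_{1,1}=\cP(4,6)$, with Chow ring $\Z[\lambda]/(24\lambda^2)$, so $12\lambda^2\neq0$. On a connected test family $Z\times BA$ we can write $\lambda=\ell+u$, with $\ell\in A^1(Z)$ and $u\in A^1(BA)$. The stabilizers have order dividing $12$, so $12u=0$. Thus $12\lambda^2$ restricts to the torsion class $12\ell^2$, which has degree zero. No characteristic number with values in $A^*(BA)$ detects $12\lambda^2$, whereas each of its lifts to cobordism is detected.

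\section{The cycle class map}\label{sec:cycle}

Our next goal is Theorem \ref{thm:cycle}. On a variety, $\tK$ agrees with ordinary cohomology once $h$ is large. This fails on $\X$, which has cohomology in arbitrarily high degrees. We remove the high degrees by a Koszul construction on a system of parameters, in the spirit of \cite{BC}. The number of parameters is the $p$-rank. That short resolutions control the map from cobordism to cohomology is an idea of Conner and Smith \cite{CS}.

We fix a prime $p$, and write $H$ for cohomology with coefficients in $\Z_p$.

\subsection{Systems of parameters}

\begin{lemma}\label{lem:sop}
Suppose that the $p$-rank of $\X$ is at most $\rho$. There are homogeneous $\zeta_1,\dots,\zeta_\rho\in\Z[c_1,\dots,c_r]$, of degrees as large as we wish, such that $A^*(\X)/(p,\zeta)$ and $H^*(\X)/(p,\zeta)$ are finite.
\end{lemma}

\begin{proof}
It is enough to show that $A^*(\X)/p$ and $H^*(\X)/p$ are finite modules of dimension at most $\rho$ over $\FF_p[c_1,\dots,c_r]$. We can then take powers of a system of parameters for their direct sum.

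The Serre spectral sequence of $X_0\to\X\to B\mathrm{GL}_r$ shows that $H^*(\X)$ is finite over $\Z_p[c_1,\dots,c_r]$. The ring $H^*(\X,\FF_p)$ is the $U(r)$-equivariant cohomology of the compact manifold of unitary frames of $W$. Its dimension is the $p$-rank, by Quillen's theorem \cite[Theorem 7.7]{Qui}.

For Chow groups, finiteness is Lemma \ref{lem:finite}(2). The line bundles $L_i$ present the flag bundle as $\Fl=[Y/\Gm^r]$ for an algebraic space $Y$. Stratify $Y$ so that on each stratum the stabilizer is a constant group $A$, and the stratum is a trivial $\Gm^r/A$-torsor. The equivariant Chow groups of the stratum are killed by the characters trivial on $A$. These generate an ideal $I_A\subset\FF_p[t_1,\dots,t_r]$ whose quotient has dimension equal to the $p$-rank of $A$. By the localization sequence, the product of the ideals $I_A$ kills $A^*(\Fl)/p$. This module contains $A^*(\X)/p$, and the bound follows.
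\end{proof}

We regard the $\zeta_i$ also as cobordism classes, by evaluating them on the cobordism Chern classes of $W$.

\begin{lemma}\label{lem:ann}
Suppose that the $\zeta_i$ have codimension greater than $d$. For every $h=p^n-1$, the annihilator of $J=(\zeta_1,\dots,\zeta_\rho)$ in $R=\tK^*(\X)$ is concentrated in degrees $0,\dots,2d$ modulo $2h$.
\end{lemma}

\begin{proof}
By Nakayama's lemma, $A^j(\X)\otimes\Z_p$ lies in $(\zeta)$ for all large $j$. So there is an $l$ such that it lies in $(\zeta)^2$ for all $j>l$. By descending induction on $j$, the image of $\Omega^j(X_m)$ in $R_m$ lies in $J^2R_m$ for $j>l$. The ideal $J^2$ is closed. By Remark \ref{rem:kernel}, it therefore contains the kernel of $R\to R_l$.

By Proposition \ref{prop:known}(3), the $\zeta_i$ are torsion in $\Omega^*(X_l)$, and $R_l\otimes\Q$ is concentrated in the stated degrees. Hence $J_\Q=J_\Q^2$, and $R_\Q/J_\Q$ is concentrated in those degrees. A finitely generated ideal equal to its square is generated by an idempotent, so it meets its annihilator trivially. Since $R$ is torsion-free, the annihilator of $J$ embeds in $R_\Q/J_\Q$.
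\end{proof}

\subsection{Stabilizers of rank at most three}

\begin{theorem}[The cycle class map]\label{thm:cycle}
The map $A^*(\X)\otimes\Z_p\to H^*(\X,\Z_p)$ is an isomorphism if the $p$-rank of $\X$ is at most $1$. It is an isomorphism onto the even cohomology if the $p$-rank is at most $2$, and it is injective if the $p$-rank is at most $3$.
\end{theorem}

\begin{proof}
Let $\rho\in\{1,2,3\}$ bound the $p$-rank. Fix a cohomological degree $j\ge0$ and put $S=X_j$. Restriction to $S$ is bijective on $H^j$, and also on $A^{j/2}$ when $j$ is even. Choose the $\zeta_i$ as in Lemma \ref{lem:sop}, of codimension greater than $\dim S+j+1$. Let $\sigma$ be the sum of their cohomological degrees.

\emph{Step 1: the Koszul construction.} Let $Q$ be an $MU$-module spectrum, and let $Y$ be $\X$ or $S$. The function spectrum $F(Y_+,Q)$ is a module over the commutative ring spectrum $F(\X_+,MU)$. Tensor it over this ring with the cofibers of $\zeta_1,\dots,\zeta_\rho$, and let $Q^i_\zeta(Y)$ be $\pi_{-i}$ of the result. This is natural in $Y$, exact in $Q$, and commutes with homotopy limits in $Q$.

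There is a finite spectral sequence from the Koszul homology $\mathcal K_q$ of $\zeta$ on $Q^*(Y)$, for $0\le q\le\rho$, to $Q^*_\zeta(Y)$. Its differentials lower $q$ by at least two and raise the total degree by one. Its edge map is the natural map from $\mathcal K_0=Q^*(Y)/(\zeta)$. A class of degree $i$, placed in the Koszul summand indexed by $I\subset\{1,\dots,\rho\}$, has total degree $i+\sum_{\nu\in I}(|\zeta_\nu|-1)$, where $|\zeta_\nu|$ is the cohomological degree.

For $Q=H$ and $Y=\X$, the Koszul homology is finitely generated over $\Z_p$ by Lemma \ref{lem:sop}. So there is a $C\ge0$ with $H^i_\zeta(\X)=0$ for $i>C$. Only now do we choose $h=p^n-1$, with
$$2h>C+\sigma+2\dim S+j+3 .$$

\emph{Step 2: from $H$ to $\tK$.} The spectrum $k$ is the limit of its Postnikov tower, whose layers are $\Sigma^{2hl}H$ for $l\ge0$. Therefore $k^i_\zeta(\X)=0$ for $i>C+1$. The cofiber sequence $\Sigma^{2h}k\to k\to H$ then gives $k^j_\zeta(\X)\cong H^j_\zeta(\X)$, and we obtain a map
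$$\theta:H^j(\X)\to H^j_\zeta(\X)\cong k^j_\zeta(\X)\to\tK^j_\zeta(\X).$$

For $2\dim S-2h<i<2h$, the Atiyah--Hirzebruch spectral sequence gives $H^i(S)=k^i(S)=\tK^i(S)$. In total degrees $j-1$ and $j$, the Koszul summands with $I\ne\emptyset$ involve only negative degrees $i$ in this range, so they vanish on $S$. Hence $Q^j_\zeta(S)=H^j(S)$ for $Q=H,k,\tK$. In particular,
\begin{equation}\label{eq:theta}
H^j(\X)\xrightarrow{\ \theta\ }\tK^j_\zeta(\X)\longrightarrow\tK^j_\zeta(S)=H^j(S)
\end{equation}
is the restriction isomorphism.

\emph{Step 3: the spectral sequence for $\tK$ on $\X$.} By Proposition \ref{prop:morava}, $R=\tK^*(\X)$ is even. So $\mathcal K_q$ lies in total degrees congruent to $q$ modulo $2$. The top group $\mathcal K_\rho$ is the annihilator of $J$. By Lemma \ref{lem:ann} it lies in total degrees $\sigma-\rho,\dots,\sigma-\rho+2d$ modulo $2h$. By our choices, $\mathcal K_\rho$ vanishes in total degrees $j-1$ and $j$.

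If $j$ is even, a differential reaching $\mathcal K_0$ in degree $j$ could only come from $\mathcal K_3$ in degree $j-1$. Likewise, the only other group that could contribute to degree $j$ is $\mathcal K_2$. We conclude that:
\begin{itemize}
\item[(a)] if $j$ is even, $(R/J)^j\to\tK^j_\zeta(\X)$ is injective;
\item[(b)] if $j$ is even and $\rho\le2$, this map is bijective;
\item[(c)] if $j$ is odd and $\rho=1$, then $\tK^j_\zeta(\X)=0$.
\end{itemize}

\emph{Step 4: conclusion.} By (c) and \eqref{eq:theta}, the odd cohomology vanishes when $\rho=1$.

Let $j$ be even. By \eqref{eq:large}, restricting algebraic classes to $S$ gives a map
$$\kappa:R^j\to A^{j/2}(S)\otimes\Z_p .$$
It kills the part of $J$ in degree $j$, because $\zeta_i=0$ in $\Omega^*(S)$. Its composition with the cycle class map is the restriction $R^j\to\tK^j(S)=H^j(S)$.

Suppose that $\alpha\in A^{j/2}(\X)\otimes\Z_p$ has cycle class zero, and lift it to $\tilde\alpha\in\Omega^{j/2}(\X)\otimes\Z_p$. The image of $\tilde\alpha$ in $k^j(\X)$ lifts $\mathrm{cl}(\alpha)$. So the image of $\tilde\alpha$ in $\tK^j_\zeta(\X)$ is $\theta(\mathrm{cl}(\alpha))=0$. By (a), its image in $R$ lies in $J$. Thus $\alpha|_S=\kappa(\tilde\alpha)=0$, and $\alpha=0$.

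Finally let $\rho\le2$ and $z\in H^j(\X)$. By (b), $\theta(z)$ is the image of some $y\in R^j$. By \eqref{eq:theta}, $z|_S=\mathrm{cl}(\kappa(y))$. Hence $z$ is a cycle class.
\end{proof}

\begin{example}\label{ex:sharp}
The bounds are sharp. The stack $B(\Z/p)^2$ has $H^3\neq0$. The stack $B(\Z/p)^3$ has a class in $H^4$ that is not algebraic \cite{AH}. Let $G$ be the product of $\Z/2$ with the extraspecial group $2^{1+4}_+$, so that $G$ has $2$-rank four. Then $BG$ has a nonzero polynomial in Chern classes in $A^3$ that vanishes in $H^6(BG,\Z)$ \cite{Tot97}. All three stacks have the weak Chow--K\"unneth property; for groups of order $32$ this is proved in \cite{Tot16}.
\end{example}

\section{Application to moduli stacks}

It remains to verify the weak Chow--K\"unneth property in examples. With integer coefficients it need not pass to finite quotients, so we must keep track of the automorphisms of dual graphs. We do this by a variant of Totaro's treatment of wreath products \cite{Tot99}.

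\subsection{Elementary stacks}

\begin{definition}
The \emph{elementary} stacks form the smallest class of finite type quotient stacks with the following properties.
\begin{enumerate}
\item $\Spec\CC$ is elementary.
\item Open substacks of, and vector bundles over, elementary stacks are elementary.
\item A stack is elementary if some closed substack and its complement are.
\item A stack is elementary if, for every $m$, some vector bundle over it has an elementary open substack whose complement has codimension greater than $m$ in each fiber.
\end{enumerate}
\end{definition}

By homotopy invariance and localization, elementary stacks have the weak Chow--K\"unneth property. Taking the product with a fixed stack respects rules (2)--(4), so products of elementary stacks are elementary.

The stack $B\mathrm{GL}_n$ is elementary, by (4) and Schubert cells. It follows that $\Gm$-torsors and projective bundles over elementary stacks are elementary, and so are $B\mu_n$ and weighted projective stacks. The stack $B\mathrm{PGL}_2=B\mathrm{SO}_3$ is elementary as well. It is the open set of nondegenerate forms in $\Sym^2E\otimes\det E^{-1}$, where $E$ is the universal bundle on $B\mathrm{GL}_3$.

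\begin{definition}
A \emph{base} is a quotient stack $\B$ with finite \'etale covers $\D_1,\dots,\D_l$ of constant degree. To \emph{refine} it, we pass to the stack of decompositions $\D_i=\D_i'\sqcup\D_i''$ with prescribed degrees, and replace $\D_i$ by its two parts. A base is \emph{good} if it and all its iterated refinements are elementary.
\end{definition}

Let $\Map_\B(\D_1,\Y)$ be the stack of objects of $\B$ together with a morphism from their cover $\D_1$ to $\Y$. We say that it is obtained by \emph{decorating} $\D_1$ with $\Y$.

\begin{lemma}\label{lem:decorate}
If $(\B;\D_1,\dots,\D_l)$ is good and $\Y$ is elementary, then $\Map_\B(\D_1,\Y)$, with the pullbacks of $\D_2,\dots,\D_l$, is good.
\end{lemma}

\begin{proof}
Consider the class of stacks $\Y$ for which the statement holds over all good bases. We show that it obeys rules (1)--(4). Decorating $\D_1$ commutes with refining the other covers, so we only need to check that $\Map_\B(\D_1,\Y)$ is elementary.

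Rule (1) is clear. \'Etale locally on $\B$, decoration is the product with a power of $\Y$. So it takes open substacks to open substacks and vector bundles to vector bundles, and it preserves the codimension bound in (4). This gives (2) and (4).

For (3), let $\Y'\subset\Y$ be closed with complement $\Y''$. Stratify $\Map_\B(\D_1,\Y)$ by the number of points sent to $\Y'$. Each stratum is obtained from a refinement $\D_1=\D_1'\sqcup\D_1''$ by decorating $\D_1'$ with $\Y'$ and then $\D_1''$ with $\Y''$. It is elementary by two applications of the hypothesis.
\end{proof}

For instance, $BS_2$ with its universal double cover is good. So $[\Y^2/S_2]$ is elementary whenever $\Y$ is.

\begin{lemma}\label{lem:bases}
The following bases are good.
\begin{enumerate}
\item The stack of smooth genus zero curves with disjoint \'etale divisors $D_1,\dots,D_l$ of given degrees.
\item The stack of the same data together with a double cover, possibly disconnected, branched along the sum $D$ of some specified $D_i$.
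\end{enumerate}
\end{lemma}

\begin{proof}
A refinement of either base is of the same kind, so it suffices to show that these stacks are elementary. Consider the stack of smooth genus zero curves with $l$ line bundles of given degrees. It is $B\mathrm{PGL}_2\times B\Gm^l$ if all degrees are even, and $B\mathrm{GL}_2\times B\Gm^{l-1}$ otherwise. The stack (1) is open in the vector bundle of sections of these line bundles. For (2) we add a line bundle $L$ of degree $\frac12\deg D$, and pass to the $\Gm$-torsor of isomorphisms $L^2\cong\cO(D)$.
\end{proof}

\subsection{Stable maps}

In a labeled tree, the part lying on one side of an edge will be called a \emph{branch}. Every finite tree has a central vertex or a central edge, which is preserved by all its automorphisms.

\begin{proposition}\label{prop:maps}
The stack $\Mb_{0,n}(G/P,\beta)$ has the weak Chow--K\"unneth property.
\end{proposition}

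\begin{proof}
When nonempty, it is a projective stack \cite{FP,KP}. Choose a one-parameter subgroup of the maximal torus with the same fixed points as the torus. The Bia\l ynicki-Birula decomposition \cite[Theorem 5.27]{AHR}, see also \cite{Opr}, stratifies the stack by affine space bundles over the components of the fixed locus. After reparametrizing the action these are weighted affine bundles, whose structure groups are special \cite[Lemma 4.1]{AO}. Pullback to them is therefore onto on Chow groups over every field. So it is enough to show that the fixed locus is elementary.

We recall its description from \cite{Kon}. The variety $G/P$ has finitely many fixed points and invariant curves. In a fixed map, all special points go to fixed points. Each component is either contracted, or is a cover $z\mapsto z^\delta$ of an invariant curve with special points among $0$ and $\infty$. Stratify the fixed locus by the dual tree, labeled with these discrete data.

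The stack of branches with given labels is elementary, by induction on their size. Indeed, if the first component of the branch is not contracted, this stack is the product of $B\mu_\delta$ with at most one stack of smaller branches. Suppose that it is contracted. We then take the base of Lemma \ref{lem:bases}(1), with one divisor for the attaching point, one for each marking, and one for each type of smaller branch. We decorate the last divisors with the corresponding stacks of branches, and apply Lemma \ref{lem:decorate}.

A stratum whose tree has a central vertex is built from branches in the same way. A stratum with a central edge is $\Y\times\Y'$ or $[\Y^2/S_2]$, for stacks of branches $\Y,\Y'$.
\end{proof}

\subsection{Stable curves}

The stack $\Hb_g$ is a smooth connected closed substack of $\Mb_g$. It parametrizes stable curves with an involution that has finitely many fixed points and a nodal quotient of genus zero; see \cite[Section 1]{Per}.

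\begin{proposition}\label{prop:hyp}
The stack $\Hb_g$ and its universal curve are elementary.
\end{proposition}

\begin{proof}
Over each component of the quotient, the normalization of the curve is a smooth double cover. The curve is recovered by three kinds of gluing. Over an \emph{odd} node of the quotient, two ramification points are identified. Over an \emph{even} node, two unramified fibers are identified by an isomorphism of $\mu_2$-torsors. Over certain smooth points, the two points of an unramified fiber are identified with each other. We stratify by the dual tree of the quotient, labeled with the numbers of branch points and of points of each kind.

For a branch attached at an odd node, let $\Y$ be the stack of such branches. At an even node, let $\Y$ be the stack of branches with a trivialization of the fiber over the attaching point. Using the involution, we can twist a branch by any $\mu_2$-torsor. This identifies objects of $\Y$ with branches whose fiber is identified with that torsor. So in both cases, attaching branches along an \'etale divisor amounts to decorating it with $\Y$.

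The first component of an odd branch gives a base as in Lemma \ref{lem:bases}(2). That of an even branch gives a base as in Lemma \ref{lem:bases}(1), since there is a unique double cover with given branch divisor and a trivialized fiber. By induction, every $\Y$ is elementary.

A stratum with a central vertex is a decorated base of the second kind. A stratum with a central edge is $\Y\times\Y'$ or $[\Y^2/S_2]$, multiplied by $B\mu_2$ if the node is even. This proves the statement for $\Hb_g$.

For the universal curve, we stratify further by the position of the marked point, and use its image in the quotient as the center of the tree. A marked point over a node of the quotient gives $\Y\times\Y'$ or $[\Y^2/S_2]$. Any other marked point gives a decorated base as in Lemma \ref{lem:bases}. The base is of the second kind if the involution fixes the point, and of the first kind otherwise.
\end{proof}

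\begin{proposition}\label{prop:three}
The stacks $\Mb_3$ and $\Mb_{3,1}$ are elementary.
\end{proposition}

\begin{proof}
We use the stratification of \cite{Per}, and regard $\Mb_{3,1}$ as the universal curve. The part over $\Hb_3$ is covered by Proposition \ref{prop:hyp}.

Consider a curve outside $\Hb_3$ with no separating node. It has no separating pair of nodes either, since the two sides would have genus one and the curve would be hyperelliptic. Its dualizing sheaf is then very ample \cite[Theorem 3.6]{CFHR}, so it is a plane quartic. These curves form an open substack of the vector bundle $\Sym^4E\otimes\det E^{-1}$ on $B\mathrm{GL}_3$. Their universal curve is open in the bundle of quartics through a point of the universal plane.

The remaining curves consist of a core with no separating node and $l\in\{1,2,3\}$ tails in $\Mb_{1,1}=\cP(4,6)$. By Lemma \ref{lem:decorate}, it is enough to show that the cores, with their divisor of attaching points, form a good base. For $l=3$ this is Lemma \ref{lem:bases}(1).

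For $l\le2$ we put the attaching points at infinity. If $l=2$, the core is
$$y^2=a_0x^4+a_2x^2+a_3x+a_4,\qquad a_0\ne0,$$
and ordering the two points allows us to set $a_0=1$. If $l=1$, the core is
$$y^2=x^5+a_2x^3+\dots+a_5\quad\text{or}\quad y^2=x^6+a_2x^4+\dots+a_6,$$
according to whether the attaching point is a Weierstrass point or not. These equations are unique up to rescaling $x$ and $y$. So each of these stacks of cores is open in the quotient of a representation by a torus.

Now add a marked point. If it lies on a tail, we refine the base to single out that tail, and decorate it with $\Mb_{1,2}$. This stack is the union of $\cP(4,6)$ and an open substack of $\cP(2,3,4)$; see \cite[Section 6.3]{AO}. Otherwise the point lies on the core, away from the attaching points. For $l=3$ we use Lemma \ref{lem:bases}(1) again. For $l\le2$, a point $(x,y)$ of the affine curve allows us to eliminate the constant coefficient, and we again get an open substack of the quotient of a representation by a torus. The only point left is the second point at infinity of the sextic, and it adds no parameter.
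\end{proof}

\begin{theorem}[Moduli stacks]\label{thm:moduli}
Theorems \ref{thm:MU}, \ref{thm:test}, \ref{thm:ring} and \ref{thm:cycle} apply to $\Mb_2$, $\Mb_{2,1}$, $\Mb_3$, $\Mb_{3,1}$, $\Hb_g$ and $\Mb_{0,n}(G/P,\beta)$. The integral cycle class map is
\begin{enumerate}
\item an isomorphism onto the even cohomology for $\Mb_2$ and $\Mb_{2,1}$;
\item injective for $\Mb_3$ and $\Mb_{3,1}$;
\item for $\Mb_{0,n}(G/P,\beta)$ with $\beta$ of degree $e$ in a projective embedding, bijective if $e\le3$, an isomorphism onto the even cohomology if $e\le5$, and injective if $e\le7$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\Mb_2=\Hb_2$, the first statement follows from Propositions \ref{prop:maps}, \ref{prop:hyp} and \ref{prop:three}. The Chow and cohomology groups are finitely generated in each degree, so the rest can be checked one prime at a time.

The automorphism group of a stable curve of genus $g\ge2$ acts faithfully on $\operatorname{Pic}^0$ \cite[Theorem 1.13]{DM}, and hence on its $g$-dimensional Lie algebra. So $\Mb_g$ and its universal curve have $p$-rank at most $g$. This gives (1) and (2).

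Suppose that an automorphism of a genus zero stable map fixes the $e$ preimages of a general hyperplane. It is then the identity on every noncontracted component, and by stability on the whole curve. So the stabilizers embed in $S_e$, whose $p$-rank is $\lfloor e/p\rfloor$. This gives (3).
\end{proof}

\begin{thebibliography}{EKMM97}

\bibitem[AB21]{AB} M.~Abouzaid and A.~J.~Blumberg, \emph{Arnold conjecture and Morava $K$-theory}, arXiv:2103.01507.

\bibitem[AMS21]{AMS} M.~Abouzaid, M.~McLean, and I.~Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem[AHR20]{AHR} J.~Alper, J.~Hall, and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020), 675--738.

\bibitem[AO23]{AO} V.~Arena and S.~Obinna, \emph{The integral Chow ring of weighted blow-ups}, with an appendix by D.~Abramovich, V.~Arena, and S.~Obinna, arXiv:2307.01459.

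\bibitem[AH62]{AH} M.~F.~Atiyah and F.~Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962), 25--45.

\bibitem[BDL25]{BDL} L.~Battistella and A.~Di~Lorenzo, \emph{Integral Chow rings of modular compactifications of $\mathcal M_{1,n\le6}$}, arXiv:2505.04587.

\bibitem[BC94]{BC} D.~J.~Benson and J.~F.~Carlson, \emph{Projective resolutions and Poincar\'e duality complexes}, Trans. Amer. Math. Soc. \textbf{342} (1994), 447--488.

\bibitem[Bis24]{Bis} E.~Bishop, \emph{The integral Chow ring of $\Mb_{1,3}$}, arXiv:2402.05020.

\bibitem[CL22]{CL} S.~Canning and H.~Larson, \emph{On the Chow and cohomology rings of moduli spaces of stable curves}, arXiv:2208.02357.

\bibitem[CFHR99]{CFHR} F.~Catanese, M.~Franciosi, K.~Hulek, and M.~Reid, \emph{Embeddings of curves and surfaces}, Nagoya Math. J. \textbf{154} (1999), 185--220.

\bibitem[Che13]{Che} M.~C.~Cheng, \emph{Poincar\'e duality in Morava $K$-theory for classifying spaces of orbifolds}, arXiv:1305.2731.

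\bibitem[CS69]{CS} P.~E.~Conner and L.~Smith, \emph{On the complex bordism of finite complexes}, Publ. Math. IH\'ES \textbf{37} (1969), 117--221.

\bibitem[DM69]{DM} P.~Deligne and D.~Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969), 75--109.

\bibitem[Des09]{Des} D.~Deshpande, \emph{Algebraic cobordism of classifying spaces}, arXiv:0907.4437.

\bibitem[DLPV21]{DLPV} A.~Di~Lorenzo, M.~Pernice, and A.~Vistoli, \emph{Stable cuspidal curves and the integral Chow ring of $\Mb_{2,1}$}, arXiv:2108.03680.

\bibitem[EG98]{EG} D.~Edidin and W.~Graham, \emph{Equivariant intersection theory}, Invent. Math. \textbf{131} (1998), 595--634.

\bibitem[EKMM97]{EKMM} A.~D.~Elmendorf, I.~Kriz, M.~A.~Mandell, and J.~P.~May, \emph{Rings, modules, and algebras in stable homotopy theory}, Amer. Math. Soc., 1997.

\bibitem[FP97]{FP} W.~Fulton and R.~Pandharipande, \emph{Notes on stable maps and quantum cohomology}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), 45--96.

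\bibitem[GS96]{GS} J.~P.~C.~Greenlees and H.~Sadofsky, \emph{The Tate spectrum of $v_n$-periodic complex oriented theories}, Math. Z. \textbf{222} (1996), 391--405.

\bibitem[HM13]{HM} J.~Heller and J.~Malag\'on-L\'opez, \emph{Equivariant algebraic cobordism}, J. Reine Angew. Math. \textbf{684} (2013), 87--112.

\bibitem[HKR00]{HKR} M.~J.~Hopkins, N.~J.~Kuhn, and D.~C.~Ravenel, \emph{Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. \textbf{13} (2000), 553--594.

\bibitem[KP01]{KP} B.~Kim and R.~Pandharipande, \emph{The connectedness of the moduli space of maps to homogeneous spaces}, Symplectic geometry and mirror symmetry, World Scientific, 2001, 187--201.

\bibitem[Kon95]{Kon} M.~Kontsevich, \emph{Enumeration of rational curves via torus actions}, Progr. Math. \textbf{129} (1995), 335--368.

\bibitem[Kre09]{Kre} A.~Kresch, \emph{On the geometry of Deligne--Mumford stacks}, Proc. Sympos. Pure Math. \textbf{80}, Part 1 (2009), 259--271.

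\bibitem[Lan70]{Lan} P.~S.~Landweber, \emph{Coherence, flatness and cobordism of classifying spaces}, Proc. Advanced Study Inst. on Algebraic Topology, Aarhus, 1970, 256--269.

\bibitem[Lar21]{Lar} E.~Larson, \emph{The integral Chow ring of $\overline M_2$}, Algebr. Geom. \textbf{8} (2021), 286--318.

\bibitem[LM07]{LM} M.~Levine and F.~Morel, \emph{Algebraic cobordism}, Springer, 2007.

\bibitem[Mum65]{Mum} D.~Mumford, \emph{Picard groups of moduli problems}, Arithmetical Algebraic Geometry, Harper \& Row, 1965, 33--81.

\bibitem[Opr06]{Opr} D.~Oprea, \emph{Tautological classes on the moduli spaces of stable maps to $\PP^r$ via torus actions}, Adv. Math. \textbf{207} (2006), 661--690.

\bibitem[Per23]{Per} M.~Pernice, \emph{The (almost) integral Chow ring of $\Mb_3$}, arXiv:2303.13614.

\bibitem[Qui71]{Qui} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. \textbf{94} (1971), 549--572.

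\bibitem[RWY98]{RWY} D.~C.~Ravenel, W.~S.~Wilson, and N.~Yagita, \emph{Brown--Peterson cohomology from Morava $K$-theory}, $K$-Theory \textbf{15} (1998), 147--199.

\bibitem[Str99]{Str99} N.~P.~Strickland, \emph{Products on $MU$-modules}, Trans. Amer. Math. Soc. \textbf{351} (1999), 2569--2606.

\bibitem[Str00]{Str00} N.~P.~Strickland, \emph{$K(n)$-local duality for finite groups and groupoids}, Topology \textbf{39} (2000), 733--772.

\bibitem[Tot97]{Tot97} B.~Totaro, \emph{Torsion algebraic cycles and complex cobordism}, J. Amer. Math. Soc. \textbf{10} (1997), 467--493.

\bibitem[Tot99]{Tot99} B.~Totaro, \emph{The Chow ring of a classifying space}, Proc. Sympos. Pure Math. \textbf{67} (1999), 249--281.

\bibitem[Tot16]{Tot16} B.~Totaro, \emph{The motive of a classifying space}, Geom. Topol. \textbf{20} (2016), 2079--2133.

\bibitem[Vis15]{Vis} A.~Vishik, \emph{Algebraic cobordism as a module over the Lazard ring}, Math. Ann. \textbf{363} (2015), 973--983.

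\end{thebibliography}

\end{document}
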